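# Anticanonical minimal models exist, but minimal models of generalized pairs need not

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a klt pair with pseudoeffective anticanonical divisor has an anticanonical minimal model if and only if it is potentially klt. This holds in every dimension and for real boundaries. More generally, the MMP with scaling terminates for potentially klt triples with rational adjoint class. Rationality cannot be dropped: we give a pseudoeffective generalized klt pair on a smooth Calabi–Yau threefold that has no minimal model. Hence termination of flips is false for generalized pairs with real nef part. We also give a smooth fourfold on which no anticanonical MMP terminates.

## 1. Introduction

We work over ℂ. Throughout, X is a ℚ-factorial projective variety, and divisors have real coefficients unless otherwise stated. We write σ_E(D) for Nakayama's asymptotic order of a pseudoeffective divisor D along a prime divisor E over X.

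A triple (X,Δ,D), with Δ ≥ 0 and D pseudoeffective, is *potentially klt* (*pklt*) if

$$\inf_E\big(A_{X,\Delta}(E)-\sigma_E(D)\big)>0 .$$

A pair (X,Δ) is pklt if (X,Δ,−(K_X+Δ)) is a pklt triple [CP]. A generalized klt pair (X,B+M) in the sense of [BZ] gives a pklt triple (X,B,M).

An *anticanonical minimal model* of (X,Δ) is a −(K_X+Δ)-nonpositive birational contraction to a ℚ-factorial klt pair (Y,Δ_Y) with −(K_Y+Δ_Y) nef.

### Previous results

For pklt pairs, anticanonical minimal models were known to exist when −(K_X+Δ) is big [CP, CJK], in dimension two [CJKL], and when −(K_X+Δ) is assumed to have a birational Zariski decomposition (see [St]).

Choi, Jang and Lee [CJL] construct an MMP for pklt triples and an anticanonical MMP for klt pairs. They conjecture that both terminate (Conjectures 3.3 and 5.4). Assuming the second conjecture, they obtain a dichotomy for rational Δ (Theorem 5.5): pklt pairs have anticanonical minimal models, and all other pairs have "non-admissible models".

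For ordinary klt pairs with big boundary, termination with scaling is in [BCHM], and full termination is due to Hashizume [Ha]. Hacon and Wang [HW], building on preprints of OpenAI, proved termination with scaling for all klt pairs with rational boundary. They record the case of generalized klt pairs as open, and conjecture that every sequence of generalized flips terminates [HW, Conjecture 1.3]. When the nef part is a positive combination of nef Cartier divisors, existence of generalized minimal models reduces to the ordinary case [TX].

### New results

**Theorem A.** *Let (X,Δ) be a klt pair with −(K_X+Δ) pseudoeffective. It has an anticanonical minimal model if and only if it is pklt. In that case every −(K_X+Δ)-MMP with scaling of an ample divisor terminates with such a model.*

Let Psef⁺(X) ⊂ N¹(X)_ℝ be the convex cone generated by the rational pseudoeffective classes.

**Theorem B.** *Let (X,Δ,D) be a pklt triple with L = K_X+Δ+D in Psef⁺(X). Then every L-MMP with scaling of an ample divisor terminates with a minimal model.*

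**Corollary C.** *Let (X,Δ) be a pklt pair, for example a klt Calabi–Yau pair or a klt pair with −(K_X+Δ) nef.*

1. *Every pseudoeffective ℚ-divisor on X has a minimal model, and a birational Zariski decomposition with rational coefficients.*
2. *Every rational class in the closed movable cone is nef on a small ℚ-factorial modification of X.*
3. *If Δ is rational and dim X ≤ 4, every −(K_X+Δ)-MMP terminates.*

Some rationality hypothesis is needed in Theorem B. For irrational movable D this is visible in Oguiso's example [Og]. It is needed even when D is nef.

**Theorem D.** *There are a smooth projective threefold X with K_X ∼ 0, a smooth prime divisor T and a nef ℝ-divisor M with the following property. For every 0 < b < 1, the pseudoeffective generalized klt pair (X, bT+M) has no minimal model. Every (K_X+bT+M)-MMP, with or without scaling, contains infinitely many flips.*

This disproves [HW, Conjecture 1.3], its version with scaling, and [CJL, Conjecture 3.3].

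Following [CJL], call an extremal ray on a klt variety Y *admissible* if it is (K_Y+D)-negative for some pklt triple (Y,0,D) with D big. The anticanonical MMP contracts admissible K_Y-positive rays, and stops only when none is left.

**Theorem E.** *There is a smooth projective fourfold X, with a smooth anticanonical divisor, such that every ℚ-factorial klt birational contraction Y of X is smooth and has an admissible K_Y-positive flipping ray. Thus no anticanonical MMP on X terminates, and X has neither an anticanonical minimal model nor a non-admissible model.*

So [CJL, Conjecture 5.4] is false. The first half of their dichotomy holds without it, and the second half fails.

### Inputs and scope

The proof of Theorem B follows the strategy of [HW]: approximate σ uniformly, show that it has countably many limit values, and deduce a bound on Cartier indices. We carry it out for programs that can make singularities worse, and for real classes.

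Theorems A and B and Corollary C use one result from a 2026 preprint, Theorem 3.1 below. We quote it from [HW] and do not reprove it. Theorems D and E do not depend on it. We do not prove termination without scaling for rational data, beyond Corollary C(3).

## 2. Uniform approximation

Fix a klt pair (X,Δ). An *integral valuation* is v = c·ord_E with c a positive integer. Put A(v) = c·A_{X,Δ}(E) and σ_v = c·σ_E.

Since (X,Δ) is klt, every divisor G satisfies |v(G)| ≤ C_G·A(v) for a constant C_G. Likewise A_W(v) ≤ C_W·A(v) for any log resolution W.

**Lemma 2.1.** *Let D be pseudoeffective, H ample and δ > 0.*

1. *For all small t > 0 and all v, we have 0 ≤ σ_v(D) − σ_v(D+tH) ≤ δA(v).*
2. *There is an effective G ≡ D+H with |v(G) − σ_v(D)| ≤ δA(v) for all v.*

*In particular σ_v(D) ≤ C·A(v) for a constant C.*

*Proof.* Let p: W → X be a log resolution. Choose ℚ-divisors D_k converging numerically to D, with D_k − D and D_k − D_{k+1} ample. Fix a positive integer s and put J_k = 𝒥(W, s‖p\*D_k‖).

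These ideals decrease with k. By Nadel vanishing and Castelnuovo–Mumford regularity, there is one line bundle P such that every P⊗J_k is globally generated. The spaces H⁰(P⊗J_k) stabilize, so J_k equals a fixed ideal J for k ≫ 0.

For m large and divisible and G_k general in (1/m)|mD_k|, we have J_k = 𝒥(s·p\*G_k). Subadditivity and the definition of multiplier ideals [La, Chapters 9 and 11] give

$$v(J_k)\le s\,\sigma_v(D_k)\le s\,v(G_k)\le v(J_k)+A_W(v).$$

Also σ_v(D_k) → σ_v(D). So for k ≫ 0, independently of v, the three numbers σ_v(D_k), σ_v(D) and v(G_k) lie in an interval of length A_W(v)/s. Take s large.

For small t the class D_k − D − tH is ample, so σ_v(D_k) ≤ σ_v(D+tH) ≤ σ_v(D). This proves (1).

For (2), take k so large that D+H−D_k is ample. Add to G_k a general effective divisor in that class with sufficiently small coefficients. ∎

The next lemma is [CJKL, Proposition 4.1] when the coefficients are rational.

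**Lemma 2.2.** *The triple (X,Δ,D) is pklt if and only if, for some ε > 0, we have σ_v(D) ≤ (1−ε)A(v) for all v.*

*Proof.* The condition is sufficient because inf A > 0.

Conversely, suppose A(v) − σ_v(D) ≥ η > 0 for all v. Fix H. For 0 < δ ≤ 1/2 take G_δ ≡ D+H as in Lemma 2.1(2). Then

$$A(v)-(1-\delta)v(G_\delta)\ge(1-\delta)\big(A(v)-\sigma_v(D)\big)\ge\eta/2 .$$

So the pairs (X, Δ+(1−δ)G_δ) are η/2-lc, and their boundaries have bounded numerical class. By Birkar's bound on lc thresholds [Bi, Theorem 1.8], there is t > 0, independent of δ, such that (X, Δ+(1−δ+t)G_δ) is lc. Letting δ → 0 gives (1+t)σ_v(D) ≤ A(v). ∎

The following lemma adapts [HW, Proposition 3.2].

**Lemma 2.3.** *For each pseudoeffective L there is a countable set 𝓔 ⊂ ℝ with this property: if v_i are integral valuations with A(v_i) bounded, then every limit point of σ_{v_i}(L) lies in 𝓔.*

*Proof.* Choose effective divisors G_k with |v(G_k) − σ_v(L)| ≤ A(v)/k for all v. Choose a tower of log resolutions X ← W_1 ← W_2 ← ⋯ with reduced snc divisors Σ_k on W_k. We require Σ_k to contain all exceptional divisors and the supports of the pullbacks of G_k and Σ_{k−1}.

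Let 𝓔 be the additive monoid generated by the numbers σ_Q(L), where Q is a component of some Σ_k.

Suppose A_{W_1}(v_i) ≤ N and σ_{v_i}(L) converges. Since (W_k,Σ_k) is lc,

$$v_i(\Sigma_k)+v_i(K_{W_k/W_1})\le N .$$

Pass to a diagonal subsequence. Then for each k and each component Q of Σ_k, the integer v_i(Q) is eventually a constant c_k(Q).

The integers lim_i v_i(K_{W_k/W_1}) are nondecreasing in k and bounded, so they are eventually constant. From then on, c_{k+1} vanishes on the divisors exceptional over W_k. Hence it agrees with c_k on strict transforms. Since Σ_Q c_k(Q) ≤ N, the formal sum Σ_Q c_k(Q)·ord_Q is independent of k for k ≫ 0. Write it as Σ_Q c(Q)·ord_Q.

For such k we have lim_i v_i(G_k) = Σ_Q c(Q)·ord_Q(G_k). Letting k → ∞ gives

$$\lim_i\sigma_{v_i}(L)=\sum_Q c(Q)\,\sigma_Q(L)\in\mathcal E .\qquad∎$$

## 3. Proof of Theorem B

We use the following theorem of OpenAI, in the form stated in [HW, Theorem 4.1]. Here divisorial valuations are allowed any positive scaling.

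**Theorem 3.1.** *Let (V_i,o_i) be a sequence of algebraic Gorenstein klt germs of fixed dimension n ≥ 2. Suppose a finite cyclic group G_i acts on an affine representative of V_i, fixes o_i, and admits a semi-invariant local generator of the canonical sheaf. Choose γ_i ∈ G_i.*

*After passing to a subsequence, there are a constant C, a positive integer l, and divisorial valuations w_i centred at o_i, such that A_{V_i}(w_i) ≤ C and*

$$w_i(h)\equiv l\,a \pmod{\mathbb Z}$$

*for every nonzero semi-invariant rational function h on which γ_i acts by exp(2π√−1·a).*

**Lemma 3.2.** *Let y_i be closed points of ℚ-factorial klt varieties Y_i of dimension n ≥ 2. Let Γ_i ⊂ Cl(𝒪_{Y_i,y_i}) be finite subgroups, with characters χ_i: Γ_i → ℝ/ℤ.*

*After passing to a subsequence, there are a positive integer l and integral valuations v_i centred at y_i, with A_{Y_i}(v_i) bounded, such that v_i(B) ≡ l·χ_i(B) mod ℤ for every Weil divisor B with class in Γ_i.*

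*Proof.* Enlarge Γ_i to contain the canonical class, and extend χ_i. Let π: V_i → Y_i be the abelian quasi-étale cover near y_i associated with Γ_i. Its Galois group is the character group of Γ_i, and it has a single point over y_i.

For B with class in Γ_i, we have π\*B = div(h_B) near that point, where the Galois group acts on h_B by evaluation at B. In particular V_i is Gorenstein klt and has a semi-invariant canonical generator.

Apply Theorem 3.1 to γ_i = χ_i and the group it generates. Let v_i be the restriction of w_i to ℂ(Y_i). It is integer-valued, A_{Y_i}(v_i) = A_{V_i}(w_i), and v_i(B) = w_i(h_B). ∎

Now let (X,Δ,D) and L be as in Theorem B, and let H be ample with L+H nef. Write the MMP with scaling as X = X_0 ⇢ X_1 ⇢ ⋯. Let G_i denote the transform on X_i of a divisor G, and let λ_i be the least t ≥ 0 with L_i+tH_i nef.

By Lemmas 2.1 and 2.2, for every t > 0 there is an effective big G ≡ D+tH with (X,Δ+G) klt. While λ_i > t, our program is a (K_X+Δ+G)-MMP with scaling. So by [BCHM] it can be run, and only finitely many steps have λ_i > t. No fibration occurs, because L is pseudoeffective.

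Suppose the program is infinite. Then λ_i → 0, and all but finitely many steps are flips.

**Step 1: estimates.** Put

$$F_i(G,v)=v(G)-v(G_i).$$

This is linear in G. By the negativity lemma it depends only on the numerical class of G. For effective G we have F_i(G,v) ≤ v(G). Taking infima and limits gives

$$F_i(G,v)\le\sigma_v(G)\quad\text{for all pseudoeffective }G. \tag{1}$$

In particular F_i(H,v) ≤ 0.

The map X ⇢ X_i is (L+λ_iH)-nonpositive, and L_i+λ_iH_i is nef. Hence

$$\sigma_v(L+\lambda_iH)\le F_i(L+\lambda_iH,v)\le F_i(L,v)\le\sigma_v(L).$$

By Lemma 2.1(1) there are δ_i → 0 such that, for all v,

$$0\le\sigma_v(L)-F_i(L,v)\le\delta_iA(v). \tag{2}$$

We also have F_i(L,v) ≥ 0. Together with (1) and Lemma 2.2, this gives

$$A_{X_i}(v)\ge A_{X_i,\Delta_i}(v)=A(v)+F_i(L,v)-F_i(D,v)\ge\varepsilon A(v). \tag{3}$$

So the X_i are klt, and a bound for A_{X_i}(v) gives a bound for A(v) that is independent of i.

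**Step 2: rational coordinates.** Let V ⊂ N¹(X)_ℝ be the smallest rational subspace containing L. By hypothesis L lies in a rational polyhedral cone Π of pseudoeffective classes. By minimality of V, it lies in the interior of Π∩V in V. We can therefore write

$$L\equiv r_1L^1+\dots+r_kL^k,\qquad r_j>0,$$

where the L^j are pseudoeffective Cartier divisors forming a basis of V. By minimality of V again, the r_j are linearly independent over ℚ.

Put f_i(v) = (F_i(L^j,v))_j ∈ ℝ^k. By (1) and Lemma 2.1, each coordinate of f_i(v) is at most C·A(v). Since ⟨r,f_i(v)⟩ = F_i(L,v) ≥ 0, we obtain

$$\|f_i(v)\|\le C'A(v), \tag{4}$$

with C′ independent of i and v.

**Step 3: the Cartier indices of the L^j_i are bounded.** Suppose not. Along a subsequence there are closed points x_i ∈ X_i such that the subgroups Γ_i ⊂ Cl(𝒪_{X_i,x_i}) generated by L^1_i, …, L^k_i have orders tending to infinity.

Evaluation on these generators embeds the character group of Γ_i in (ℝ/ℤ)^k. Along a further subsequence, the images converge in the Hausdorff topology to a closed subgroup. This subgroup is infinite, because a torus has no small subgroups and the orders are unbounded. So it contains a circle {τu mod ℤ^k : τ ∈ ℝ} with 0 ≠ u ∈ ℤ^k. Note that ⟨r,u⟩ ≠ 0.

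Fix any τ ∈ ℝ, and choose characters χ_i converging to τu. Along a subsequence, Lemma 3.2 and (3) give a positive integer l and integral valuations v_i, with A(v_i) bounded, such that

$$f_i(v_i)\to -l\tau u\quad\text{in }(\mathbb R/\mathbb Z)^k .$$

Here we used that v_i(L^j) ∈ ℤ. By (4) we may assume that f_i(v_i) → z − lτu in ℝ^k, for some z ∈ ℤ^k. Then (2) gives

$$\sigma_{v_i}(L)\to\langle r,z\rangle-l\tau\langle r,u\rangle .$$

By Lemma 2.3 this limit lies in a countable set 𝓔 that does not depend on τ. There are only countably many choices for l, z and the limit, and these determine τ. As τ was an arbitrary real number, this is a contradiction.

**Step 4: conclusion.** By Step 3 there is a positive integer R with f_i(v) ∈ R⁻¹ℤ^k for all i and all integral v.

For i ≫ 0 choose a closed point x_i in the flipping locus of X_i. Apply Lemma 3.2 with trivial groups. Along a subsequence we get integral valuations v_i centred at x_i, with A(v_i) bounded. Put

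$$d_i=F_{i+1}(L,v_i)-F_i(L,v_i).$$

Then d_i > 0, since v_i is centred in the flipping locus [KM, Lemma 3.38]. By (4) and the bound on denominators, the d_i lie in a finite set. But d_i → 0 by (2), a contradiction.

So the program ends with L_i nef. Each step preserves the pklt property and does not decrease the log discrepancies of the triple [CJL, §2]. The result is therefore a minimal model of the triple. ∎

## 4. Anticanonical minimal models

To allow real boundaries we need a rationality statement.

**Proposition 4.1.** *If (X,Δ) is a pklt pair, then L = −(K_X+Δ) lies in Psef⁺(X).*

*Proof.* Write Δ = Σ b_jB_j with the B_j distinct prime divisors and b_j > 0. Let 𝒜 be the smallest rational affine subspace of ⊕ℝB_j containing Δ. It suffices to show that −(K_X+Δ′) is pseudoeffective for all Δ′ ∈ 𝒜 near Δ.

Suppose instead that Δ−Θ_k ∈ 𝒜, Θ_k → 0, and L+Θ_k is not pseudoeffective. By Lemma 2.2 there is ε > 0 with (1+ε)σ_v(L) ≤ (1−3ε)A(v) for all v.

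Choose ample H_k so small that ε(L+Θ_k)+H_k is not pseudoeffective. By Lemma 2.1, choose an effective G_k ≡ (1+ε)L+H_k with v(G_k) ≤ (1−2ε)A(v) for all v. For k ≫ 0, the divisor

$$\Gamma_k=\Delta+\varepsilon\Theta_k+G_k$$

satisfies Γ_k ≥ Δ/2 and A_{X,Γ_k}(v) ≥ εA(v). So the pairs (X,Γ_k) are η-lc for a fixed η > 0. Moreover K_X+Γ_k ≡ ε(L+Θ_k)+H_k is not pseudoeffective.

By [BCHM], a (K_X+Γ_k)-MMP ends with a Mori fibre space Y_k → Z_k. The general fibres are η-lc Fano varieties, so they form a bounded family [Bi, Theorem 1.1]. Take a general complete intersection curve C_k in a general fibre, with −K_{Y_k}·C_k bounded independently of k.

The map Y_k ⇢ X is an open immersion outside a subset of codimension two, and C_k avoids that subset and the singular locus. So C_k is a moving curve in the smooth locus of X, with (K_X+Γ_k)·C_k < 0.

It follows that the integers K_X·C_k and B_j·C_k are bounded. After passing to a subsequence, the rational affine function

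$$g(\Delta')=-(K_X+\Delta')\cdot C_k$$

is independent of k. We have g(Δ) ≥ 0 and g(Δ−Θ_k) < 0, so g(Δ) = 0. Then g vanishes on 𝒜, contradicting g(Δ−Θ_k) < 0. ∎

**Proof of Theorem A.** Put L = −(K_X+Δ). If (X,Δ) is pklt, then (X,Δ,(1+ε)L) is pklt for small ε > 0, by Lemma 2.2. Its adjoint divisor is εL. By Proposition 4.1 and Theorem B, every L-MMP with scaling ends with L_Y nef. The pair (Y,Δ_Y) is klt by (3).

Conversely, let Y be an anticanonical minimal model. On a common resolution write p\*L = q\*L_Y+F with F ≥ 0. Since L_Y is nef, σ_v(L) ≤ v(F). Hence

$$A(v)-\sigma_v(L)\ge A(v)-v(F)=A_{Y,\Delta_Y}(v).$$

The right side has positive infimum, so (X,Δ) is pklt. ∎

**Proof of Corollary C.** Put L = −(K_X+Δ), and let D be a pseudoeffective ℚ-divisor. By Lemmas 2.1 and 2.2, the triple (X,Δ,L+δD) is pklt for small δ > 0. Its adjoint divisor is δD, so Theorem B gives a minimal model Y of D. On a common resolution, p\*D = q\*D_Y+F is a rational Zariski decomposition. This proves (1).

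If D lies in the closed movable cone, then σ_E(D) = 0 for every prime divisor E on X. By inequality (1) of §3, no divisor is contracted. This proves (2).

For (3), let p\*L = P+F be the Zariski decomposition just obtained, and take a small rational ε > 0. Consider the generalized pair with boundary Δ+(1+ε)p_\*F and nef part (1+ε)P. Its log discrepancies are A(v)−(1+ε)σ_v(L) > 0, and its adjoint divisor is εL. It is pseudoeffective with rational nef part, so its flips terminate in dimension at most four by [CT]. ∎

## 5. A generalized klt pair with no minimal model

We prove Theorem D, using Beauville's rigid Calabi–Yau threefold [Be].

**Construction.** Let ω be a primitive cube root of unity and E = ℂ/ℤ[ω]. The scalar action of μ₃ on E³ has 27 fixed points. Blow them up to obtain X̂, and put X = X̂/μ₃. The group acts by reflections along the exceptional planes, so X is smooth and K_X ∼ 0.

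Let S ⊂ X̂ be the strict transform of E²×{0}. It is the blow-up of E² at nine points. If e is the sum of its nine exceptional curves, then S|_S ≡ −e. Put T = S/μ₃ ⊂ X. This is a smooth prime divisor, and its pullback to X̂ is S.

Let m ∈ N¹(E²)_ℝ be the class of the semipositive hermitian form |z₁−√2·z₂|². It is nef, m² = 0, and it spans an irrational ray. Every curve on E² is nef. So by the Hodge index theorem, m has positive degree on every curve in E².

The pullback of m under X̂ → E³ → E² is μ₃-invariant. It descends to a nef class M on X. The class M has positive degree on every curve in T other than the images of the nine exceptional curves.

Since M is nef on X and (X,bT) is klt, (X,bT+M) is generalized klt. Its adjoint class is D = M+bT, which is pseudoeffective.

**Lemma 5.1.** *For a > 0, the class (M+aT)|_T is not pseudoeffective.*

*Proof.* Its pullback to S is m−ae. Suppose this has a Zariski decomposition P+N. Since m·(m−ae) = 0, we get m·P = m·N = 0. So P is a multiple of m, and N is supported on the exceptional curves. Pushing forward to E² gives P ≡ m. Then N+ae ≡ 0, which is impossible. ∎

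**Proof of Theorem D.** Suppose there is a minimal model Y. On a common resolution p: W → X, q: W → Y we have

$$p^*D\equiv q^*D_Y+F,$$

where D_Y is nef and F ≥ 0 is q-exceptional. Put

$$G=b\,p^*T-F\equiv q^*D_Y-p^*M .$$

Then −G is q-nef and q_\*G ≥ 0. By the negativity lemma G ≥ 0. Thus p_\*G = aT with 0 ≤ a ≤ b.

The class M+aT = p_\*q\*D_Y is the pushforward of a nef class, so it is a limit of movable classes. Its restriction to T is therefore pseudoeffective. By Lemma 5.1, a = 0.

Hence the strict transform T_W of T is not a component of G, and it has coefficient b > 0 in F. In particular T_W is q-exceptional. Take a q-contracted curve C ⊂ T_W through a general point of T_W. Then p\*M·C > 0 and G·C ≥ 0. But

$$0=q^*D_Y\cdot C=p^*M\cdot C+G\cdot C,$$

a contradiction.

The D-MMP can be continued whenever the transform of D is not nef [CJL, Theorems 1.1–1.4]. It cannot reach a Mori fibre space, because D is pseudoeffective, and we have shown that it cannot reach a minimal model. Only finitely many steps are divisorial, so it contains infinitely many flips. ∎

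## 6. A fourfold on which no anticanonical MMP terminates

We prove Theorem E. The construction turns an infinite chain of threefold flops into inverse flips of a ℙ¹-bundle. It draws on the master spaces of [Th] and on chains of flops like the one in [Le].

### The threefold

Let S ⊂ ℙ¹×ℙ¹×ℙ² be a general hypersurface of degree (2,2,3). Then K_S ∼ 0, and the three hyperplane classes H₀, H₁, h form a basis of N¹(S)_ℝ. They span Nef(S), since each projection to two factors contracts a curve.

Forgetting the first ℙ¹ gives a generically finite map of degree two. It contracts 54 disjoint smooth rational curves with normal bundle 𝒪(−1)². Its covering involution is the flop of these curves. This involution fixes H₁ and h, and sends H₀ to 2H₁+3h−H₀. The same holds with the two ℙ¹ factors exchanged.

Put N = H₁−H₀. Iterating the two involutions gives small modifications S_k ≅ S, for k ∈ ℤ, with

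$$\operatorname{Nef}(S_k)=\langle H_k,H_{k+1},h\rangle,\qquad H_k=H_0+kN+\tfrac32k(k-1)h .$$

The flop S_k ⇢ S_{k+1} crosses the wall ⟨H_{k+1},h⟩. Its flopping curves C satisfy N·C = −1.

The points H_k lie on a parabola, so the union 𝒞 of these nef cones is a closed convex cone. Its boundary consists of the ray of h and the faces ⟨H_k,H_{k+1}⟩. Each of these faces is pulled back from ℙ¹×ℙ¹, so no boundary class is big. Hence 𝒞 is the pseudoeffective cone of S.

### The fourfold

Let π: X = ℙ_S(𝒪⊕𝒪(N)) → S. It has disjoint sections T⁻ and T⁺ with normal bundles −N and N, and −K_X ∼ T⁻+T⁺.

A class D on X is determined by its restrictions D⁻, D⁺ ∈ N¹(S)_ℝ to these sections. They satisfy D⁺−D⁻ = ℓ(D)·N, where ℓ(D) is the degree of D on a fibre of π. For i ≤ j put

$$\mathcal N_{i,j}=\{D:\ D^-\in\operatorname{Nef}(S_i),\ D^+\in\operatorname{Nef}(S_j),\ \ell(D)\ge0\}.$$

**Proposition 6.1.** *For all i ≤ j there is a smooth projective small modification X_{i,j} of X with these properties.*

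1. *The transforms of T⁻ and T⁺ are disjoint, and are the models S_i and S_j. Every class D restricts to them as D⁻ and D⁺.*
2. *Nef(X_{i,j}) = 𝒩_{i,j}.*
3. *X_{i,j} has an admissible K-positive flipping ray, and its flip is X_{i,j+1}.*

*Proof.* Put X_{i,i} = ℙ_{S_i}(𝒪⊕𝒪(N)). Property (1) is clear, and (2) follows by writing D = π\*D⁻+ℓ(D)T⁺. Assume (1) and (2) for X_{i,j}. We prove (3), and then (1) and (2) for X_{i,j+1}.

*The ray.* Choose a rational class D with D⁻ ample on S_i, with ℓ(D) > 0, and with D⁺ in the relative interior of ⟨H_{j+1},h⟩. Then D lies in the relative interior of a facet of the nef cone, and D−εT⁺ is ample for small ε > 0.

So D is nef and big, and it supports an extremal ray R. Its null locus is the union of the 54 flopping curves C ⊂ T⁺ = S_j. These curves have T⁺·C = −1, K·C = 1, and normal bundle 𝒪(−1)³.

*Admissibility.* By Nakamaye's theorem [La, Theorem 10.3.5], D ∼_ℚ A+B, where A is ample and B ≥ 0 contains neither T⁻ nor T⁺. Take a general effective A′ ∼_ℚ A/2. For 0 < δ′ ≪ δ ≪ 1, the divisor

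$$\Theta=(1-\delta')(T^-+T^+)+\delta(B+A')$$

is a big klt boundary, and

$$(K+\Theta)\cdot C=\delta'-\tfrac{\delta}{2}\,A\cdot C<0 .$$

Thus (X_{i,j},0,Θ) is pklt and R is admissible. The contraction of R and its flip exist and are projective. Call the flip X_{i,j+1}.

*Property (1).* By uniqueness of flips, X_{i,j+1} is obtained by blowing up each C and contracting the exceptional ℙ¹×ℙ² onto ℙ². So it is smooth. The flip does not affect T⁻ or a general fibre of π, and it induces the flop S_j ⇢ S_{j+1} on T⁺.

*Property (2).* Every nef class on X_{i,j+1} lies in 𝒩_{i,j+1}. Conversely, let D ∈ 𝒩_{i,j+1}. The segment from D⁻ to D⁺ lies in 𝒞, so it meets the wall ⟨H_{j+1},h⟩ at a point D⁺−aN with 0 ≤ a ≤ ℓ(D).

Then D−aT⁺ lies in 𝒩_{i,j} and is trivial on R. So it remains nef on X_{i,j+1}. Hence D is nonnegative on curves not contained in T⁺. It is nef on T⁺ by assumption, so it is nef. ∎

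**Proof of Theorem E.** Let X ⇢ Y be a birational contraction to a ℚ-factorial klt projective variety. By Proposition 6.1 it suffices to show that Y is one of the X_{i,j}.

An effective divisor on X containing neither T⁻ nor T⁺ has both restrictions in 𝒞 and has ℓ ≥ 0. So its class lies in some 𝒩_{i,j}, and it is nef on X_{i,j}.

In particular, every prime divisor P ≠ T^± is nef on some X_{i,j}. By the negativity lemma, P is not exceptional over Y.

The divisors T^± are not uniruled. Every divisor exceptional over a klt variety is uniruled, since it is contracted by a suitable relative MMP on a log resolution. So T^± are not exceptional over Y either, and X ⇢ Y is small.

The transform of a general very ample divisor on Y is nef on some X_{i,j}. By the negativity lemma, X_{i,j} ⇢ Y is then a morphism. It is small and Y is ℚ-factorial, so it is an isomorphism. ∎

The pair (X,T⁻+T⁺) is lc, so σ_v(−K_X) ≤ A_X(v) for all v. Thus Corollary C(3) becomes false if "potentially klt" is weakened to "potentially log canonical".
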